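\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sign}{sign}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Compressible flows with density-dependent bulk viscosity]{Global weak solutions for three-dimensional compressible flows with density-dependent bulk viscosity and non-monotone pressure}
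\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Global finite-energy weak solutions are constructed for the barotropic Navier--Stokes equations in a bounded three-dimensional domain, with no-slip boundary conditions, constant shear viscosity, and a bulk viscosity depending on the density. The data may be large and contain vacuum. The pressure is any locally Lipschitz function with power growth. The proof attaches to each fluid particle a probability distribution of densities, and shows by a superposition argument that this distribution remains a Dirac mass. The result covers the Vaigant--Kazhikhov model in three dimensions. For constant viscosities, it removes the growth condition on the derivative of the pressure from the existence theorem of Bresch and Jabin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

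The motion of a viscous barotropic fluid with density $\rho$ and velocity $u$ is described by
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_t\rho+\div(\rho u)=0,\\
&\partial_t(\rho u)+\div(\rho u\otimes u)+\nabla P(\rho)=\mu\Delta u+\nabla\big((\mu+\lambda(\rho))\div u\big).
\end{aligned}\right.
\end{equation}
We consider this system in a bounded domain $\Omega\subset\R^3$, with $u=0$ on $\partial\Omega$ and a constant shear viscosity $\mu>0$. When $\lambda$ is constant and $P(\rho)=\rho^\gamma$, global weak solutions were constructed by Lions \cite{Lions} for $\gamma\geq9/5$, and by Feireisl, Novotn\'y, and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. The main difficulty is that no a priori estimate prevents the density from oscillating. The classical argument excluding oscillations uses both that the viscosities are constant and that the pressure is monotone.

The law $\lambda(\rho)=\rho^\beta$ was studied by Vaigant and Kazhikhov \cite{VK}, who obtained global solutions with large data in two dimensions for $\beta>3$. Their theory has been extended to $\beta>4/3$ and to slip boundary conditions \cite{HL,FLL}, but it rests on two-dimensional estimates. In three dimensions, weak solutions with density-dependent viscosities are known under the Bresch--Desjardins relation \cite{VY,LX,BVY}, which is incompatible with a constant $\mu$. They are also known for models without inertia \cite{BNP}. To our knowledge, the existence of global weak solutions to \eqref{NS} in three dimensions, for general large data and non-constant $\lambda$, has remained open.

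For constant viscosities, Feireisl \cite{F02} treated pressures which are increasing outside a bounded interval. Bresch and Jabin \cite{BJ} allowed a loss of monotonicity at arbitrarily large densities. They work on the torus, with $P$ comparable to $\rho^\gamma$ at infinity, and in three dimensions they require
\begin{equation}\label{BJ}
|P'(\rho)|\leq C\rho^{\tilde\gamma-1},\qquad \gamma>\tfrac35\big(\max\{2,\tilde\gamma\}+1\big).
\end{equation}

Our aim is to remove both restrictions at once. In Theorem~\ref{thm:existence} we prove that \eqref{NS} has global weak solutions whenever $P$ and $2\mu+\lambda$ are locally Lipschitz and comparable at infinity to $\rho^\gamma$ and $\rho^\beta$, respectively, with
\begin{equation}\label{range}
\gamma>1,\qquad \beta\geq0,\qquad \max\{\beta,\gamma\}>\tfrac32,\qquad 3\beta+5\gamma\geq9 .
\end{equation}
Neither function has to be monotone, and nothing is assumed on the growth of their derivatives. The range \eqref{range} contains every $\gamma>1$ if $\beta>3/2$, every $\gamma>3/2$ if $\beta\geq1/2$, and every $\gamma\geq9/5$ if $\beta=0$.

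The method comes from multi-population dynamics. Morandotti and Solombrino \cite{MS}, building on \cite{AFMS}, describe an agent by its position and by a probability measure on a space of labels. This measure evolves under the adjoint of a linear operator determined by the global state of the system. A superposition principle then turns the Eulerian description into a Lagrangian one, where uniqueness is a question about ordinary differential equations. We take the value $\xi$ of the density as the label. A sequence of approximate solutions then produces a limit model in which
\begin{itemize}
\item a particle moves according to $\dot x=u(t,x)$;
\item it carries a mass-weighted distribution of labels $\ell$, which formally solves $\dot\ell=\mathcal T^*(t,x)\ell$, where
\[
\mathcal T(t,x)\phi(\xi)=-\xi\,\frac{P(\xi)-G(t,x)}{2\mu+\lambda(\xi)}\,\phi'(\xi)
\]
and $G$ is the weak limit of the effective viscous flux.
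\end{itemize}
Compactness of the densities amounts to the fact that a sharp label stays sharp. In contrast with \cite{MS}, the velocity is only Sobolev and the operator is unbounded. We overcome this by applying the superposition principle in the space of positions and labels. Almost every path has a bounded label, and the paths whose label stays below $M$ have a spatial distribution with density at most $M$. Along these paths the DiPerna--Lions calculus is available, every integrable function is integrable in time, and only the \emph{local} Lipschitz constants of $P$ and $\lambda$ matter.

Several ingredients have a long history. Evolution equations for the Young measure of the density go back to Serre \cite{Serre}, and were developed in \cite{Hil,PS} and, for one-dimensional flows with variable viscosity, in \cite{BH}. The weak continuity of the effective flux is due to Lions \cite{Lions}. Gr\"onwall's inequality along paths plays for us the role of the transported weights of \cite{BJ}. Lagrangian coordinates were used for general pressures in the compressible Stokes system by Szlenk \cite{Sz}. The use of the bulk viscosity to gain integrability of the density goes back to \cite{VK}.

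Section~\ref{sec:prel} collects the tools on transport equations. Section~\ref{sec:abstract} contains an abstract compactness result, Theorem~\ref{thm:compact}. In Section~\ref{sec:NS} we apply it twice to construct solutions of \eqref{NS}. Section~\ref{sec:further} treats two particular cases and records what is left open.

\section{Preliminaries}\label{sec:prel}

\subsection{Basic notation}
Throughout, $\Omega\subset\R^3$ is a bounded domain with smooth boundary, $T>0$ is arbitrary, and $Q=(0,T)\times\Omega$. We write $L^pL^q$ for $L^p(0,T;L^q(\Omega))$, and $C_wL^q$ for the weakly continuous curves from $[0,T]$ to $L^q(\Omega)$. Functions on $Q$ are extended by zero to $(0,T)\times\R^3$, and Borel representatives are fixed.

We say that $\partial_tz+\div(zu)=S$ \emph{with datum} $z_0$ if
\[
-\iint z(\partial_t\psi+u\cdot\nabla\psi)-\int z_0\,\psi(0,\cdot)=\iint S\psi\qquad\text{for all }\psi\in C_c^\infty([0,T)\times\R^3).
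\]
Inequalities are understood in the same way, with $\psi\geq0$.

We set $\cR_{ij}=\partial_i\partial_j\Delta^{-1}$ on $\R^3$ and sum over repeated indices. If $v_n\wto v$ in $L^p(\R^3)$ and $w_n\wto w$ in $L^q(\R^3)$, with $1<p,q<\infty$ and $1/p+1/q=1/s<1$, then \cite[Lemma~3.4]{FNP}
\begin{equation}\label{divcurl}
v_n\cR_{ij}w_n-w_n\cR_{ij}v_n\wto v\cR_{ij}w-w\cR_{ij}v\qquad\text{in }L^s(\R^3).
\end{equation}
We denote by $\mathbf B$ the Bogovski\u\i\ operator \cite[Chapter~3]{NS}. For $1<p<\infty$, it maps functions $f\in L^p(\Omega)$ with zero mean boundedly into $W_0^{1,p}(\Omega;\R^3)$, and $\div\mathbf Bf=f$. Moreover, $\|\mathbf B\div F\|_{L^p}\leq C\|F\|_{L^p}$ if $F$ has zero normal trace.

\subsection{Functional setting}
The space of labels is $[0,\infty)$, with variable $\xi$. A sequence $\rho_n\geq0$ which is bounded in $L^1(Q)$ generates, up to a subsequence, a Young measure $\nu_{t,x}\in\mathcal P([0,\infty))$. We write
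\[
\av g(t,x)\coloneqq\int g(t,x,\xi)\,\de\nu_{t,x}(\xi).
\]
If $g=g(\xi)$ is continuous and $g(\rho_n)$ is equi-integrable, then $g(\rho_n)\wto\av g$ in $L^1(Q)$. The sequence converges in measure if and only if $\nu_{t,x}$ is a Dirac mass almost everywhere.

Let $\cB$ be the class of all $b\in C^2([0,\infty))$ such that $b(0)=0$ and $b$, $(1+\xi)b'$, $b''$ are bounded. We set $b^\sharp(\xi)\coloneqq b(\xi)-\xi b'(\xi)$. A solution $\rho\geq0$ of the continuity equation with datum $\rho_0$ is \emph{renormalized} if
\begin{equation}\label{renorm}
\partial_tb(\rho)+\div(b(\rho)u)=b^\sharp(\rho)\div u\quad\text{with datum }b(\rho_0),\qquad\text{for all }b\in\cB .
\end{equation}

\subsection{Transport by Sobolev vector fields}
In this subsection $u\in L^2(0,T;H^1_0(\Omega;\R^3))$, and a superscript $h$ denotes mollification in space at scale $h$. The first result is due to DiPerna and Lions \cite{DL}; see also \cite[Chapter~6]{NS}.

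\begin{theorem}\label{thm:DL}
Let $z\in L^2(Q)$.
\begin{itemize}
\item[(i)] We have $\div(z^hu)-(\div(zu))^h\to0$ in $L^1((0,T)\times\R^3)$ as $h\to0$.
\item[(ii)] Let $z\geq0$ solve $\partial_tz+\div(zu)=S\in L^1(Q)$ with datum $z_0\in L^1(\Omega)$. Then, for $b\in\cB$,
\[
\partial_tb(z)+\div(b(z)u)=b'(z)S+b^\sharp(z)\div u\quad\text{with datum }b(z_0).
\]
\item[(iii)] If in addition $S=0$ and $z\in L^\infty L^\Gamma$ with $\Gamma>4$, then $z\in C([0,T];L^p(\Omega))$ for $p<\Gamma$. Moreover, (ii) holds for all $b\in C([0,\infty))\cap C^1((0,\infty))$ such that $b$ and $\xi b'$ vanish as $\xi\to0$ and are $O(\xi^2)$ as $\xi\to\infty$.
\end{itemize}
\end{theorem}

The second result is Ambrosio's superposition principle; see \cite[Theorem~3.4]{AC} together with \cite[Lemma~8.1.2]{AGS}, or \cite[Theorem~5.2]{AFMS}. We write $\ev_t$ for the evaluation of a path at time $t$.

\begin{theorem}[superposition principle]\label{thm:super}
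Let $V\colon(0,T)\times\R^N\to\R^N$ be Borel. Let $(\Psi_t)$ be a Borel family of non-negative measures on $\R^N$, all with the same finite mass, such that $\int_0^T\!\int|V|\,\de\Psi_t\,\de t<\infty$ and $\partial_t\Psi_t+\div(V\Psi_t)=0$ in distributions. Then there is a finite measure $\eta\geq0$ on $C([0,T];\R^N)$, concentrated on absolutely continuous integral curves of $V$, such that $(\ev_t)_\#\eta=\Psi_t$ for a.e.\ $t$.
\end{theorem}

We will need the following consequence of Theorem~\ref{thm:DL}.

\begin{cor}\label{cor:chain}
Let $z\in L^\infty(Q)$ satisfy $\partial_tz+\div(zu)\leq S\in L^1(Q)$ with datum $z_0\in L^\infty(\Omega)$. Let $\eta$ be a finite measure concentrated on integral curves of $u$, with $(\ev_t)_\#\eta\leq M\,\de x$ for all $t\in[0,T]$. Then, for $\eta$-a.e.\ curve $X$ and a.e.\ $t$,
\begin{equation}\label{chain}
z(t,X_t)\leq z_0(X_0)+\int_0^t(S-z\div u)(s,X_s)\,\de s .
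\end{equation}
If $z$ satisfies the equation with equality, then equality holds in \eqref{chain}.
\end{cor}

\begin{proof}
Extend $(z,u,S)$ by $(z_0,0,0)$ for $t<0$. Then $\partial_tz^h\leq F_h\coloneqq S^h-(\div(zu))^h$ on $(-\infty,T)\times\R^3$. Convolve in time with a smooth probability kernel supported in $(0,\tau)$, and call the results $z^{h,\tau}$ and $F_h^\tau$. These functions are smooth, and $z^{h,\tau}(0,\cdot)=z_0^h$. Hence every integral curve satisfies
\[
z^{h,\tau}(t,X_t)\leq z_0^h(X_0)+\int_0^t\big(F_h^\tau+u\cdot\nabla z^{h,\tau}\big)(s,X_s)\,\de s .
\]
Let $\tau\to0$ and then $h\to0$. By Theorem~\ref{thm:DL}(i), the integrand converges in $L^1((0,T)\times\R^3)$ to $S-z\div u$. Also $z^{h,\tau}\to z$ and $z_0^h\to z_0$ in $L^1$. The bound on the marginals of $\eta$ turns these into convergences in $L^1(\de t\otimes\eta)$, and \eqref{chain} follows. For the last assertion, apply the result to $\pm z$.
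\end{proof}

\section{The abstract model}\label{sec:abstract}

We now list the properties of a sequence of approximate solutions which force the densities to converge strongly. The symbol $\kappa$ stands for $2\mu+\lambda$. On the constitutive functions we assume that
\begin{itemize}
\item[(K1)] $P$ and $\kappa$ are continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$, with $\inf P>-\infty$ and $\inf\kappa>0$;
\item[(K2)] $P_n$ and $\kappa_n$ are continuous and converge to $P$ and $\kappa$ locally uniformly on $[0,\infty)$.
\end{itemize}
Given $\rho_n\geq0$ and $u_n$, we set
\[
m_n\coloneqq\rho_nu_n,\qquad G_n\coloneqq P_n(\rho_n)-\kappa_n(\rho_n)\div u_n .
\]
On this sequence we assume that
\begin{itemize}
\item[(S1)] for some $r>3/2$ and $s>1$, $\rho_n$ is bounded in $L^\infty L^r$, $\rho_n|u_n|^2$ in $L^\infty L^1$, $u_n$ in $L^2(0,T;H^1_0)$, and $P_n(\rho_n)$ and $G_n$ in $L^s(Q)$;
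\item[(S2)] there are $f_n\to0$ in $L^1(Q)$ such that
\[
\partial_tm_n+\div(m_n\otimes u_n)+\nabla G_n+\mu\curl\curl u_n=f_n\qquad\text{in }\mathcal D'(Q);
\]
\item[(S3)] there are $\eps_n\geq0$ and $\rho_{0,n}\to\rho_0$ in $L^1(\Omega)$ such that, for $b\in\cB$ and for $b(\xi)=\xi$,
\begin{multline*}
\partial_tb(\rho_n)+\div(b(\rho_n)u_n)=b^\sharp(\rho_n)\div u_n\\
+\eps_n\div\big(\mathbf 1_\Omega b'(\rho_n)\nabla\rho_n\big)-\eps_n\mathbf 1_\Omega b''(\rho_n)|\nabla\rho_n|^2
\end{multline*}
with datum $b(\rho_{0,n})$;
\item[(S4)] one of the following holds:
\begin{itemize}
\item[(a)] $\eps_n=0$, and $\rho_n\div u_n$ is bounded in $L^1(Q)$;
\item[(b)] $\eps_n\to0$, $r\geq3$, and $\sqrt{\eps_n}\,\nabla\rho_n$ is bounded in $L^2(Q)$.
\end{itemize}
\end{itemize}

The equations make $\rho_n$ and $m_n$ equicontinuous in time with values in $\mathcal D'(\Omega)$. Both $r$ and $2r/(r+1)$ exceed $6/5$, so the corresponding Lebesgue spaces embed compactly in $H^{-1}(\Omega)$. Along a subsequence, which we fix from now on, we therefore have
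\begin{equation}\label{conv}
\begin{aligned}
&u_n\wto u\ \text{ in }L^2(0,T;H^1_0), &&\rho_n\to\rho\ \text{ in }C_wL^r,\\
&m_n\to m=\rho u\ \text{ in }C_wL^{\frac{2r}{r+1}},\quad &&m_n\otimes u_n\wto m\otimes u\ \text{ in }L^2L^{\frac{6r}{4r+3}},
\end{aligned}
\end{equation}
where $6r/(4r+3)>1$. We may also assume that $G_n\wto G$ in $L^s(Q)$ and that $\rho_n$ generates a Young measure $\nu$. Then $\rho=\av\xi$ solves the continuity equation with datum $\rho_0$, and in particular has constant mass.

\subsection{The equation for the labels and statement of the main result}
The main result of this section is the following.

\begin{theorem}\label{thm:compact}
Assume (K1)--(K2) and (S1)--(S4). Then $\rho_n\to\rho$ strongly in $L^1(Q)$, and $\rho$ is a renormalized solution of the continuity equation with datum $\rho_0$.
\end{theorem}

The first step is to identify the rate at which a particle with label $\xi$ expands. We define
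\begin{equation}\label{a}
a(t,x,\xi)\coloneqq\frac{P(\xi)-G(t,x)}{\kappa(\xi)} .
\end{equation}
Fatou's lemma for Young measures, (K2), and (S1) give $\av{|P|}\in L^1(Q)$. Hence $\av{|a|}\in L^1(Q)$.

\begin{proposition}\label{prop:flux}
For every bounded continuous $g\colon[0,\infty)\to\R$,
\begin{equation}\label{flux}
g(\rho_n)\div u_n\wto\av{ga}\qquad\text{in }L^2(Q).
\end{equation}
In particular, $\div u=\av a$. In case (a), for all $b\in\cB$,
\begin{equation}\label{label}
\partial_t\av b+\div(\av bu)=\av{b^\sharp a}\qquad\text{with datum }b(\rho_0).
\end{equation}
In case (b), \eqref{label} holds with $\geq$ in place of $=$ for all concave $b\in\cB$.
\end{proposition}

\begin{proof}
Fix $b\in\cB$, and set $z_n=b(\rho_n)$ and $z=\av b$. By (S3) and (S4),
\begin{equation}\label{zn}
\partial_tz_n+\div(z_nu_n)=S_n+\div F_n ,
\end{equation}
where $S_n$ is bounded in $L^1(Q)$, $F_n=0$ in case (a), and $F_n\to0$ in $L^2(Q)$ in case (b). Thus $\partial_tz_n$ is bounded in $L^1(0,T;H^{-2})$, and $z_n\to z$ in $L^2(0,T;H^{-1})$ by the Aubin--Lions--Simon lemma \cite{Simon}. It follows that $z_nu_n\wto zu$ in $L^2L^6$. Passing to a further subsequence, which does not affect the limits below, we also have $z_n(t)\wto z(t)$ weakly$^*$ in $L^\infty(\Omega)$ for a.e.\ $t$.

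We claim that
\begin{equation}\label{zG}
\iint\psi z_nG_n\to\iint\psi zG\qquad\text{for all }\psi\in C_c^\infty(Q).
\end{equation}

\emph{Step 1: a formula for $G_n$.} Choose $\varphi\in C_c^\infty(\Omega)$ equal to $1$ on the spatial support of $\psi$. Set
\begin{align*}
A_n&\coloneqq\Delta^{-1}\div(\varphi m_n),\\
C_n&\coloneqq u_n^j\cR_{ij}(\varphi m_n^i)-\cR_{ij}(\varphi m_n^iu_n^j),\\
w_n&\coloneqq(u_n\cdot\nabla\varphi)m_n+G_n\nabla\varphi-\mu\curl u_n\times\nabla\varphi+\varphi f_n .
\end{align*}
Multiplying (S2) by $\varphi$ and applying $\Delta^{-1}\div$, we get
\begin{equation}\label{Gn}
\varphi G_n=-(\partial_t+u_n\cdot\nabla)A_n+C_n+\Delta^{-1}\div w_n .
\end{equation}
The two terms containing $u_n\cdot\nabla A_n=u_n^j\cR_{ij}(\varphi m_n^i)$ cancel, so \eqref{conv} lets us pass to the limit. The same identity therefore holds for $G$ and the corresponding limit objects $A$, $C$, $w$, with $w_n\wto w$ in $L^1(Q)$.

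By the Calder\'on--Zygmund inequality, $\nabla A_n$ is bounded in $L^\infty L^{2r/(r+1)}$. In case (b), it is also bounded in $L^2(Q)$, since $m_n$ is. Moreover, $A_n\to A$ in $L^2(Q)$ by \eqref{conv}. Finally, \eqref{Gn} shows that $\partial_tA_n$ is the sum of a bounded sequence in $L^p(Q)$, for some $p>1$, and a null sequence in $L^1(Q)$. Hence, with $B_n\coloneqq A_n-A$, the sequence $(\partial_t+u_n\cdot\nabla)B_n$ is equi-integrable on $Q$.

\emph{Step 2: the last two terms in \eqref{Gn}.} By the symmetry of $\cR_{ij}$,
\[
\iint\psi z_nC_n=\iint u_n^j\big[\psi z_n\cR_{ij}(\varphi m_n^i)-\varphi m_n^i\cR_{ij}(\psi z_n)\big].
\]
Fix $p\in(6/5,2r/(r+1))$. The bracket is bounded in $L^\infty L^p$, and by \eqref{divcurl} it converges weakly in $L^p$ for a.e.\ $t$. It therefore converges strongly in $L^2(0,T;H^{-1})$, and $\iint\psi z_nC_n\to\iint\psi zC$.

Next, $\iint\psi z_n\Delta^{-1}\div w_n=-\iint w_n\cdot\nabla\Delta^{-1}(\psi z_n)$. The second factor is uniformly bounded and converges almost everywhere. So this term converges to $\iint\psi z\Delta^{-1}\div w$.

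\emph{Step 3: the material derivative.} Since $\partial_tA\in L^1(Q)$ and $\nabla A\in L^2L^{6/5}$,
\[
\iint\psi z_n(\partial_t+u_n\cdot\nabla)A\to\iint\psi z(\partial_t+u\cdot\nabla)A .
\]
To handle $B_n$ we use a truncation, in the manner of \cite{BM}. For $\delta>0$ let $\Theta(y)=\delta\tanh(y/\delta)$. The function $\psi\Theta(B_n)$ is bounded and, by Step~1, regular enough to be used in \eqref{zn} after mollification. We obtain
\begin{multline*}
\iint\psi z_n\Theta'(B_n)(\partial_t+u_n\cdot\nabla)B_n=-\iint z_n\Theta(B_n)(\partial_t+u_n\cdot\nabla)\psi\\
-\iint S_n\psi\Theta(B_n)+\iint F_n\cdot\nabla\big(\psi\Theta(B_n)\big).
\end{multline*}
The first and third integrals on the right tend to zero. The second is at most $\delta\|\psi\|_\infty\sup_n\|S_n\|_{L^1}$ in absolute value. On the left, $\Theta'(B_n)\to1$ boundedly and in measure, so by equi-integrability this factor may be dropped in the limit. Since $\delta$ is arbitrary,
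\[
\iint\psi z_n(\partial_t+u_n\cdot\nabla)B_n\to0 .
\]
Together with Step~2 and \eqref{Gn}, this proves \eqref{zG}.

\emph{Step 4: conclusion.} The convergence \eqref{zG} is trivial for constant $b$. By uniform approximation, it thus holds for every $b\in C_c([0,\infty))$. For $g\in C_c([0,\infty))$ and large $n$ we write
\[
g(\rho_n)\div u_n=\frac{gP_n}{\kappa_n}(\rho_n)-\frac g{\kappa_n}(\rho_n)\,G_n ,
\]
and (K2) gives \eqref{flux}. For bounded $g$ we cut off large values of $\xi$. This is possible because $\div u_n$ is bounded in $L^2$, $\sup_n|\{\rho_n>R\}|\to0$ as $R\to\infty$, and $\av{|a|}\in L^1(Q)$. The remaining assertions follow by passing to the limit in (S3), where the last term is non-negative for concave $b$.
\end{proof}

\subsection{Lagrangian solutions}
The density $\rho$ need not be square integrable, so the DiPerna--Lions theory does not apply to it directly. The next definition singles out the property that we need.

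\begin{defin}\label{def:lagr}
We say that $\rho$ is a \emph{Lagrangian solution} if there are a finite measure $\eta$, concentrated on integral curves of $u$, and measures $\eta_M\uparrow\eta$, $M\in\mathbb N$, such that
\[
(\ev_t)_\#\eta=\rho(t,\cdot)\,\de x\ \text{ for a.e.\ }t,\qquad(\ev_t)_\#\eta_M\leq M\,\de x\ \text{ for all }t .
\]
\end{defin}

\begin{proposition}\label{prop:lagr}
The limit $\rho$ is a renormalized solution and a Lagrangian solution.
\end{proposition}

\begin{proof}
\emph{Step 1: renormalization.} In case (b) we have $\rho\in L^2(Q)$, and Theorem~\ref{thm:DL}(ii) applies.

In case (a), let $\Phi(t,x,\xi)$ be a finite sum of products of functions in $C_c(Q)$ and $C_c([0,\infty))$. By \eqref{flux},
\[
\iint\av{\Phi\,\xi a}=\lim_{n\to\infty}\iint\Phi(t,x,\rho_n)\,\rho_n\div u_n\leq\|\Phi\|_\infty\sup_n\|\rho_n\div u_n\|_{L^1}.
\]
By density, the Radon measure $\xi a\,\de\nu_{t,x}\,\de x\,\de t$ has finite total variation. That is,
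\begin{equation}\label{xia}
\av{\xi|a|}\in L^1(Q).
\end{equation}
Let $b_K(\xi)=K\xi/(K+\xi)$. Then $b_K^\sharp(\xi)=K\xi^2/(K+\xi)^2$ lies between $0$ and $\xi$, and tends to zero as $K\to\infty$. By \eqref{label} and \eqref{xia}, the bounded functions $\av{b_K}$ solve continuity equations whose right-hand sides tend to zero in $L^1(Q)$. Moreover, $\av{b_K}\uparrow\rho$. Applying Theorem~\ref{thm:DL}(ii) to $\av{b_K}$ and letting $K\to\infty$, we get \eqref{renorm}.

\emph{Step 2: lifting to positions and labels.} Set $(\hat\nu,\hat a)=(\nu,a)$ in case (a), and $(\hat\nu,\hat a)=(\delta_\rho,\div u)$ in case (b). In both cases $\hat\nu$ has barycenter $\rho$, and \eqref{label} and \eqref{xia} hold for $(\hat\nu,\hat a)$. In case (b) this follows from \eqref{renorm} and $\rho\in L^2(Q)$.

Define measures $\Psi_t$ on $\R^3\times\R$ by
\[
\int\Phi\,\de\Psi_t\coloneqq\int_\Omega\int_{(0,\infty)}\xi\,\Phi(x,\log\xi)\,\de\hat\nu_{t,x}(\xi)\,\de x .
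\]
Their first marginal is $\rho(t,\cdot)\,\de x$. For $\phi\in C_c^\infty(\R)$, the function $b(\xi)=\xi\phi(\log\xi)$ belongs to $\cB$, and $b^\sharp(\xi)=-\xi\phi'(\log\xi)$. Therefore \eqref{label} says that
\[
\partial_t\Psi_t+\div(V\Psi_t)=0,\qquad V(t,x,y)\coloneqq\big(u(t,x),-\hat a(t,x,e^y)\big).
\]
The field $V$ is integrable with respect to $\Psi_t\,\de t$, by \eqref{xia} and since $\rho u\in L^1(Q)$. Theorem~\ref{thm:super} provides a measure $\hat\eta$ on continuous curves $(X,Y)$ with $\dot X=u(t,X)$.

\emph{Step 3: bounded labels.} Let $\eta$ be the image of $\hat\eta$ under $(X,Y)\mapsto X$. Let $\eta_M$ be the image of the restriction of $\hat\eta$ to $\{\max_{[0,T]}e^{Y}\leq M\}$. Each $Y$ is continuous on $[0,T]$, so $\eta_M\uparrow\eta$. For a.e.\ $t$,
\[
(\ev_t)_\#\eta_M\leq\Big(\int_{[0,M]}\xi\,\de\hat\nu_{t,x}(\xi)\Big)\de x\leq M\,\de x .
\]
The left-hand side is narrowly continuous in $t$, so the bound $M\,\de x$ holds for all $t$.
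\end{proof}

\subsection{Proof of Theorem~\ref{thm:compact}}
We measure the spread of the labels by a Jensen gap, and show that it vanishes along almost every path.

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $b(\xi)=\xi/(1+\xi)$. This function is concave, belongs to $\cB$, and satisfies $b^\sharp=b^2$. Set $E\coloneqq b(\rho)-\av b\in[0,1]$. For $\xi,\sigma\geq0$ we have
\begin{gather}
b(\sigma)+b'(\sigma)(\xi-\sigma)-b(\xi)=(1+\xi)\big(b(\xi)-b(\sigma)\big)^2,\label{id1}\\
|b(\xi)-b(\sigma)|\,|\xi-\sigma|=(1+\sigma)(1+\xi)\big(b(\xi)-b(\sigma)\big)^2.\label{id2}
\end{gather}
Integrating \eqref{id1} with $\sigma=\rho$ gives
\begin{equation}\label{E}
E=\av{(1+\xi)(b-b(\rho))^2}.
\end{equation}
It is therefore enough to prove that $E=0$ almost everywhere.

\emph{Step 1: a differential inequality.} Subtract \eqref{label}, or its inequality version, from \eqref{renorm}. Since $\div u=\av a$, we find
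\begin{equation}\label{Eineq}
\partial_tE+\div(Eu)\leq S\coloneqq\av{(b(\rho)^2-b^2)a}\in L^1(Q),\qquad\text{with datum }0 .
\end{equation}

Fix $R>1$. We claim that there is $L_R$ such that, for $\sigma\in[1/R,R]$ and all $\xi\geq0$,
\begin{equation}\label{onesided}
\begin{gathered}
|a(\sigma)|\leq L_R(1+|G|),\\
\sign(\xi-\sigma)\big(a(\xi)-a(\sigma)\big)\geq-L_R(1+|G|)\,|\xi-\sigma| .
\end{gathered}
\end{equation}
The first bound is clear. For $\xi\in[1/(2R),2R]$, the second follows from the local Lipschitz continuity of $P/\kappa$ and $1/\kappa$. For all other $\xi$ we have $|\xi-\sigma|\geq1/(2R)$. It then suffices to note that $1/\kappa$ is bounded, and that $P/\kappa$ is bounded on $[0,R]$ and bounded from below on $[0,\infty)$.

Now write
\[
S=-\av{(b^2-b(\rho)^2)(a-a(\rho))}-a(\rho)\av{b^2-b(\rho)^2},
\]
and suppose that $\rho(t,x)\in[1/R,R]$. Since $b$ is increasing and $0\leq b\leq1$, \eqref{onesided}, \eqref{id2}, and \eqref{E} bound the first term from above by $2L_R(1+R)(1+|G|)E$. For the second term,
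\[
\big|\av{b^2-b(\rho)^2}\big|=\big|\av{(b-b(\rho))^2}-2b(\rho)E\big|\leq2E .
\]
Consequently,
\begin{equation}\label{Sbound}
S\leq C_R(1+|G|)E\qquad\text{a.e.\ in }\{1/R\leq\rho\leq R\}.
\end{equation}

\emph{Step 2: the density along a path.} Let $\eta$ and $\eta_M$ be given by Proposition~\ref{prop:lagr}. Every statement which holds $\eta_M$-almost everywhere for all $M$ holds $\eta$-almost everywhere. In particular, for $\eta$-a.e.\ $X$, the functions $G(t,X_t)$ and $\div u(t,X_t)$ are integrable on $(0,T)$. Also $\rho(t,X_t)>0$ for a.e.\ $t$, because $(\ev_t)_\#\eta=\rho(t,\cdot)\,\de x$.

Apply Corollary~\ref{cor:chain} to \eqref{renorm}. For $\eta$-a.e.\ $X$, the function $b(\rho(t,X_t))$ agrees almost everywhere with an absolutely continuous solution of
\[
\dot\zeta=-\zeta(1-\zeta)\div u(t,X_t).
\]
This solution takes values in $(0,1)$ for a.e.\ $t$. By uniqueness for this scalar equation, it never reaches the equilibria $0$ and $1$ on $[0,T]$. Hence there is $R=R(X)$ such that $1/R\leq\rho(t,X_t)\leq R$ for a.e.\ $t$.

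\emph{Step 3: conclusion.} Apply Corollary~\ref{cor:chain} to \eqref{Eineq}, and use \eqref{Sbound}. For $\eta$-a.e.\ $X$ and a.e.\ $t$,
\[
E(t,X_t)\leq\int_0^t\Big[\big(C_{R(X)}(1+|G|)+|\div u|\big)E\Big](s,X_s)\,\de s .
\]
Gr\"onwall's lemma gives $E(t,X_t)=0$ for a.e.\ $t$. Integrating with respect to $\eta$, we obtain $\iint\rho E=0$. Where $\rho=0$ we have $\nu=\delta_0$, so that $E=0$ there as well. Thus $\nu=\delta_\rho$ almost everywhere, and $\rho_n\to\rho$ in $L^1(Q)$. The renormalization property was proved in Proposition~\ref{prop:lagr}.
\end{proof}

\section{The Navier--Stokes system}\label{sec:NS}

We return to \eqref{NS}, and set $\kappa=2\mu+\lambda$. We assume that
\begin{itemize}
\item[(c1)] $P$ is locally Lipschitz on $[0,\infty)$, and $P(0)=0$;
\item[(c2)] $\lambda$ is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$, and $2\mu+3\lambda\geq0$;
\item[(c3)] for some $C_0\geq1$, some $\beta,\gamma$ as in \eqref{range}, and all $\xi\geq0$,
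\[
C_0^{-1}\xi^\gamma-C_0\leq P(\xi)\leq C_0(1+\xi^\gamma),\qquad C_0^{-1}(1+\xi)^\beta\leq\kappa(\xi)\leq C_0(1+\xi)^\beta .
\]
\end{itemize}
By (c2), we have $\kappa/4\leq\mu+\lambda\leq\kappa$. We set $r\coloneqq\max\{\beta,\gamma\}$ and
\[
H(\xi)\coloneqq\xi\int_1^\xi\frac{P(s)}{s^2}\,\de s .
\]
The function $H$ is continuous, and lies between $c\xi^\gamma-C$ and $C(1+\xi^\gamma)$.

On the initial data we assume that
\begin{equation}\label{data}
\begin{gathered}
0\leq\rho_0\in L^q(\Omega)\ \text{ for some }q\geq\gamma\text{ with }q>\beta,\\
m_0=0\text{ a.e.\ on }\{\rho_0=0\},\qquad|m_0|^2/\rho_0\in L^1(\Omega).
\end{gathered}
\end{equation}
When $\beta<\gamma$ one may take $q=\gamma$, and \eqref{data} only says that the energy is finite.

\begin{defin}\label{def:weak}
A \emph{finite-energy weak solution} of \eqref{NS} with data $(\rho_0,m_0)$ is a pair $(\rho,u)$ such that
\begin{itemize}
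\item[(i)] $0\leq\rho\in C_wL^r$, $u\in L^2(0,T;H^1_0)$, $\rho u\in C_wL^{2r/(r+1)}$, and $P(\rho),\lambda(\rho)\div u\in L^1(Q)$;
\item[(ii)] $\rho$ is a renormalized solution of the continuity equation with datum $\rho_0$;
\item[(iii)] the momentum equation holds in $\mathcal D'(Q)$, and $(\rho u)(0)=m_0$;
\item[(iv)] for a.e.\ $t\in(0,T)$,
\begin{multline*}
\int_\Omega\Big(\frac12\rho|u|^2+H(\rho)\Big)(t)+\int_0^t\!\!\int_\Omega\Big(\mu|\nabla u|^2+(\mu+\lambda(\rho))(\div u)^2\Big)\\
\leq\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+H(\rho_0)\Big).
\end{multline*}
\end{itemize}
\end{defin}

\begin{theorem}\label{thm:existence}
Assume (c1)--(c3) and \eqref{data}. For every $T>0$, system \eqref{NS} has a finite-energy weak solution with data $(\rho_0,m_0)$.
\end{theorem}

\subsection{The truncated problem}
Let $\Gamma\coloneqq r+6$. For integers $k\geq2$ we set
\[
p_k(\xi)\coloneqq P(\xi\wedge k),\qquad P_k(\xi)\coloneqq p_k(\xi)+k^{-6}\xi^\Gamma,\qquad\lambda_k(\xi)\coloneqq\lambda\big((\xi\wedge k)\vee k^{-1}\big),
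\]
together with $\kappa_k\coloneqq2\mu+\lambda_k$ and
\[
H_k(\xi)\coloneqq\xi\int_1^\xi\frac{p_k(s)}{s^2}\,\de s+\frac{k^{-6}\xi^\Gamma}{\Gamma-1}.
\]
The functions $p_k$ and $\lambda_k$ are bounded and Lipschitz. Since $k^{-6}\xi^\Gamma\geq\xi^r$ for $\xi\geq k$, we have, with constants independent of $k$,
\begin{equation}\label{Pk}
\begin{gathered}
\min\{P_k,H_k\}\geq c\,(\xi^\gamma+k^{-6}\xi^\Gamma)-C,\qquad|P_k|\leq C(1+\xi^\gamma+k^{-6}\xi^\Gamma),\\
c\,(1+\xi\wedge k)^\beta\leq\kappa_k\leq C(1+\xi\wedge k)^\beta .
\end{gathered}
\end{equation}

Choose $\rho_{0,k}\in C^\infty(\overline\Omega)$, constant near $\partial\Omega$, with $k^{-1}\leq\rho_{0,k}\leq k$ and $\rho_{0,k}\to\rho_0$ in $L^q(\Omega)$. Then choose $m_{0,k}\in C_c^\infty(\Omega;\R^3)$ with $m_{0,k}/\sqrt{\rho_{0,k}}\to m_0/\sqrt{\rho_0}$ in $L^2(\Omega)$. Since $q\geq r$, Vitali's theorem gives
\[
k^{-6}\int\rho_{0,k}^\Gamma=\int\rho_{0,k}^r(\rho_{0,k}/k)^6\to0 .
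\]
Hence the initial energies, computed with $H_k$, converge to the right-hand side in Definition~\ref{def:weak}(iv).

\begin{proposition}\label{prop:trunc}
For each $k$, system \eqref{NS} with $(P_k,\lambda_k,H_k)$ in place of $(P,\lambda,H)$ has a finite-energy weak solution with data $(\rho_{0,k},m_{0,k})$, and its density belongs to $L^\infty L^\Gamma\cap L^{\Gamma+1}(Q)$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $k$.

\emph{Step 1: artificial diffusion.} For $\eps>0$, consider
\begin{equation}\label{epssys}
\left\{\begin{aligned}
&\partial_t\rho+\div(\rho u)=\eps\Delta\rho,\\
&\partial_t(\rho u)+\div(\rho u\otimes u)+\nabla P_k(\rho)+\eps(\nabla\rho\cdot\nabla)u=\mu\Delta u+\nabla\big((\mu+\lambda_k(\rho))\div u\big),
\end{aligned}\right.
\end{equation}
with $u=0$ and $\partial_n\rho=0$ on $\partial\Omega$, and data $(\rho_{0,k},m_{0,k})$. This system has a solution with the following properties. We have $0\leq\rho\in L^{\Gamma+1}(Q)$, $\nabla\rho\in L^2(Q)$, and $\partial_t\rho,\nabla^2\rho\in L^p(Q)$ for some $p>1$. The first equation holds almost everywhere, and the second in $\mathcal D'(Q)$. For a.e.\ $t$,
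\begin{multline}\label{epsen}
\int_\Omega\Big(\frac12\rho|u|^2+\frac{k^{-6}\rho^\Gamma}{\Gamma-1}\Big)(t)+\int_0^t\!\!\int_\Omega\Big(\mu|\nabla u|^2+(\mu+\lambda_k(\rho))(\div u)^2\Big)\\
\leq\int_\Omega\Big(\frac{|m_{0,k}|^2}{2\rho_{0,k}}+\frac{k^{-6}\rho_{0,k}^\Gamma}{\Gamma-1}\Big)+\int_0^t\!\!\int_\Omega p_k(\rho)\div u .
\end{multline}

For constant $\lambda_k$, and a power law in place of $p_k$, this is the Faedo--Galerkin construction of \cite[Section~2]{FNP}, which requires $\Gamma>4$. The two new coefficients enter that construction at three points.
\begin{itemize}
\item In the finite-dimensional problem they add terms depending on $\rho$ in a Lipschitz way, so local solvability is unaffected.
\item The Galerkin energy identity is \eqref{epsen} with equality, and with the additional term $\eps k^{-6}\Gamma\iint\rho^{\Gamma-2}|\nabla\rho|^2$ on the left. As $p_k$ is bounded, the last term in \eqref{epsen} is absorbed by the viscosity. This gives the bounds used in \cite{FNP} to continue the solution and to pass to the limit.
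\item The Galerkin densities converge almost everywhere, by parabolic compactness. Hence $p_k(\rho)$ and $\lambda_k(\rho)$ converge boundedly almost everywhere. This identifies the limits of the new terms, and makes the dissipation lower semicontinuous.
\end{itemize}

\emph{Step 2: bounds independent of $\eps$.} By \eqref{epsen}, $\rho$ is bounded in $L^\infty L^\Gamma$, $\rho|u|^2$ in $L^\infty L^1$, and $u$ in $L^2(0,T;H^1_0)$. Testing the first equation with $\rho$ gives
\[
2\eps\iint|\nabla\rho|^2\leq\int\rho_{0,k}^2+\iint\rho^2|\div u|\leq C .
\]
Testing the second one with $\mathbf B[\rho-|\Omega|^{-1}\int\rho]$ gives $\iint\rho^{\Gamma+1}\leq C$, as in \cite[Lemma~3.1]{FNP}. The only new terms in this computation are bounded by $C\iint(1+|\div u|)(1+\rho)\leq C$.

\emph{Step 3: the limit $\eps\to0$.} Assumptions (S1)--(S3) and (S4)(b) hold for the fixed functions $P_k$ and $\kappa_k$, with $\Gamma$ in place of $r$ and $f=-\eps(\nabla\rho\cdot\nabla)u$. By Theorem~\ref{thm:compact}, the densities converge strongly along a sequence, and the limit is renormalized. We can then pass to the limit in \eqref{epssys} and \eqref{epsen}. Finally, apply Theorem~\ref{thm:DL}(iii) to $b(\xi)=\xi\int_1^\xi p_k(s)s^{-2}\,\de s$, for which $b^\sharp=-p_k$. It gives
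\[
\int_0^t\!\!\int_\Omega p_k(\rho)\div u=\int_\Omega b(\rho_{0,k})-\int_\Omega b(\rho(t)),
\]
and \eqref{epsen} becomes the energy inequality with $H_k$.
\end{proof}

\subsection{Uniform estimates}
Let $(\rho_k,u_k)$ be given by Proposition~\ref{prop:trunc}.

\begin{proposition}\label{prop:est}
The sequence $(\rho_k,u_k)$ satisfies (S1) and (S4)(a). Moreover, $\kappa_k(\rho_k)$ is bounded in $L^s(Q)$ for some $s>1$.
\end{proposition}

\begin{proof}
We drop the index $k$ from the solution. All constants are independent of $k$. Set
\[
\theta\coloneqq\min\Big\{\frac12,\ \frac{2r}3-1,\ q-\beta\Big\}>0 .
\]
We note that
\begin{equation}\label{theta}
2-\beta\leq\gamma+\theta .
\end{equation}
This is clear if $\beta\geq1$. If $\beta<1$, then $r=\gamma>3/2$ and $\theta=\min\{1/2,2\gamma/3-1\}$, and \eqref{theta} follows from $3\beta+5\gamma\geq9$.

Let $\chi$ be smooth, with $0\leq\chi\leq1$, $\chi=0$ on $[0,1/2]$, and $\chi=1$ on $[1,\infty)$. For $h(\xi)=\chi(\xi)$ or $h(\xi)=\chi(\xi)\xi^\theta$, define
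\[
\Lambda_h(\xi)\coloneqq\xi\int_0^\xi(\mu+\lambda_k(s))\frac{h(s)}{s^2}\,\de s\geq0 .
\]
Since $\Lambda_h^\sharp=-(\mu+\lambda_k)h$, Theorem~\ref{thm:DL}(iii) gives, for all $\tau\in[0,T]$,
\begin{equation}\label{Lambda}
\int_\Omega\Lambda_h(\rho(\tau))-\int_\Omega\Lambda_h(\rho_{0,k})=-\int_0^\tau\!\!\int_\Omega(\mu+\lambda_k(\rho))h(\rho)\div u .
\end{equation}
As $\beta+\theta\leq q$ and $q>1$, we have $\Lambda_h\leq C(1+\xi^q)$. So the integral at time zero is bounded.

\emph{Step 1: the bound in $L^\infty L^r$.} The energy inequality and \eqref{Pk} give
\begin{equation}\label{en}
\operatorname*{ess\,sup}_{t}\int_\Omega\big(\rho|u|^2+\rho^\gamma+k^{-6}\rho^\Gamma\big)+\iint\big(|\nabla u|^2+\kappa_k(\rho)(\div u)^2\big)\leq C .
\end{equation}
This bounds $\rho$ in $L^\infty L^r$ if $r=\gamma$.

If $r=\beta$, then $\beta>1$, and $\Lambda_\chi(\xi)\geq c\,\xi(\xi\wedge k)^{\beta-1}$ for $\xi\geq2$. In particular $\kappa_k\leq C(1+\Lambda_\chi)$. By \eqref{Lambda}, \eqref{en}, and Young's inequality,
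\[
\int_\Omega\Lambda_\chi(\rho(\tau))\leq C+C\int_0^\tau\!\!\int_\Omega\Lambda_\chi(\rho).
\]
Gr\"onwall's lemma now controls $\rho^\beta$ on $\{\rho\leq k\}$, while \eqref{en} controls it on $\{\rho>k\}$.

In both cases, then, $\rho$ is bounded in $L^\infty L^r$. It follows that $\Pi\coloneqq P_k(\rho)-(\mu+\lambda_k(\rho))\div u$ is bounded in $L^1(Q)$.

\emph{Step 2: higher integrability.} Let $h(\xi)=\chi(\xi)\xi^\theta$. Denote by $\bar h(t)$ the mean of $h(\rho(t))$ over $\Omega$, and set $\varphi\coloneqq\mathbf B[h(\rho)-\bar h]$. For fixed $k$, this is an admissible test function in the momentum equation, by the usual regularization \cite[Section~4]{FNP}. Using it on $(0,\tau)$ together with \eqref{Lambda}, we get
\begin{multline}\label{bog}
\int_0^\tau\!\!\int_\Omega P_k(\rho)h(\rho)+\int_\Omega\Lambda_h(\rho(\tau))=\int_\Omega\Lambda_h(\rho_{0,k})+\int_0^\tau\bar h\int_\Omega\Pi+\Big[\int_\Omega\rho u\cdot\varphi\Big]_0^\tau\\
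+\int_0^\tau\!\!\int_\Omega\big(\mu\nabla u:\nabla\varphi-\rho u\otimes u:\nabla\varphi-\rho u\cdot\partial_t\varphi\big).
\end{multline}

The field $\varphi$ is bounded in $L^\infty(0,T;W^{1,r/\theta}_0)$, and $r/\theta>3$. Hence $\varphi$ is bounded in $L^\infty(Q)$. This controls all terms on the right except the last two. For those we use
\begin{equation}\label{holder}
\frac{1+\theta}r+\frac13\leq1 .
\end{equation}
The tensor $\rho u\otimes u$ is bounded in $L^1L^p$ with $1/p=1/r+1/3$, so \eqref{holder} controls the convective term.

For the last term, the renormalized equation gives
\[
\partial_t\varphi=-\mathbf B\div(h(\rho)u)+\mathbf B\Big[h^\sharp(\rho)\div u-\frac1{|\Omega|}\int_\Omega h^\sharp(\rho)\div u\Big].
\]
Both summands are bounded in $L^2L^p$ with $1/p=\theta/r+1/6$; for the second one we use the Sobolev embedding. On the other hand, $\rho u$ is bounded in $L^2L^{\tilde p}$ with $1/\tilde p=1/r+1/6$. So \eqref{holder} controls this term too.

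The right-hand side of \eqref{bog} is thus bounded uniformly in $\tau$. We have $P_k\geq-C$ and, for $\xi\geq2$, $\Lambda_h(\xi)\geq c\,\kappa_k(\xi)\xi^\theta$. We conclude that
\begin{equation}\label{higher}
\iint\big(|P_k(\rho)|+\kappa_k(\rho)\big)(1+\rho^\theta)+\iint\big(\rho^{\gamma+\theta}+k^{-6}\rho^{\Gamma+\theta}\big)\leq C .
\end{equation}
Since $|P_k|+\kappa_k\leq C(1+\xi^\Gamma)$, both $P_k(\rho)$ and $\kappa_k(\rho)$ are bounded in $L^{1+\theta/\Gamma}(Q)$. By \eqref{en} and H\"older's inequality, $\kappa_k(\rho)\div u$ is then bounded in $L^s(Q)$ for some $s>1$. This proves (S1).

\emph{Step 3: the bound on $\rho\div u$.} By \eqref{Pk} and \eqref{theta}, we have $\xi^2/\kappa_k(\xi)\leq C(1+\xi^{\gamma+\theta})$ for $\xi\leq k$. For $\xi>k$,
\[
\frac{\xi^2}{\kappa_k(\xi)}\leq C\Big(\frac\xi k\Big)^2k^{2-\beta}\leq C\Big(\frac\xi k\Big)^{\Gamma+\theta}k^{r+\theta}=Ck^{-6}\xi^{\Gamma+\theta}.
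\]
Therefore \eqref{en} and \eqref{higher} give
\[
\iint\rho|\div u|\leq\Big(\iint\frac{\rho^2}{\kappa_k(\rho)}\Big)^{1/2}\Big(\iint\kappa_k(\rho)(\div u)^2\Big)^{1/2}\leq C .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:existence}}
It remains to let $k\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Assumptions (K1) and (K2) hold by construction. Assumptions (S2) and (S3) hold with $f_k=0$ and $\eps_k=0$, because $\Delta u-\nabla\div u=-\curl\curl u$. Proposition~\ref{prop:est} gives (S1) and (S4)(a). By Theorem~\ref{thm:compact}, along a subsequence \eqref{conv} holds, $\rho_k\to\rho$ almost everywhere, and $\rho$ is renormalized.

By equi-integrability, $P_k(\rho_k)\to P(\rho)$ and $\lambda_k(\rho_k)\to\lambda(\rho)$ in $L^1(Q)$. Hence $(\mu+\lambda_k(\rho_k))^{1/2}$ converges strongly in $L^2(Q)$. Together with \eqref{en}, this gives
\[
(\mu+\lambda_k(\rho_k))^{1/2}\div u_k\wto(\mu+\lambda(\rho))^{1/2}\div u\qquad\text{in }L^2(Q).
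\]
Multiplying once more by the strongly convergent factor, we find that $(\mu+\lambda_k(\rho_k))\div u_k$ converges weakly in $L^1(Q)$ to $(\mu+\lambda(\rho))\div u$. Thus the momentum equation holds in the limit. The initial condition follows from \eqref{conv}.

In the energy inequality, the dissipation and the kinetic energy $\int|m|^2/(2\rho)$ are weakly lower semicontinuous. The potential energy is handled by Fatou's lemma, since $H_k\geq-C$. The initial energies converge, and Definition~\ref{def:weak}(iv) follows.
\end{proof}

\section{Further applications}\label{sec:further}

We spell out Theorem~\ref{thm:existence} in the two settings discussed in the introduction.

\subsection{Power laws}
The following is a three-dimensional existence result for the model of \cite{VK}.

\begin{cor}\label{cor:VK}
Let $P(\rho)=A\rho^\gamma$ and $\lambda(\rho)=B\rho^\beta$, with $A,B>0$ and $\beta,\gamma$ as in \eqref{range}. For all data satisfying \eqref{data} and all $T>0$, system \eqref{NS} with no-slip boundary conditions has a finite-energy weak solution.
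\end{cor}

This includes the range $\beta>3$, $\gamma>1$ of the two-dimensional theory of Vaigant and Kazhikhov. It also includes the exponent $\gamma=7/5$ of a diatomic gas, for every $\beta>3/2$.

\subsection{Constant viscosities}
For $\beta=0$ we obtain the following statement.

\begin{cor}\label{cor:BJ}
Let $\lambda$ be constant, with $2\mu+3\lambda\geq0$, and let $\gamma\geq9/5$. Let $P$ be any locally Lipschitz function on $[0,\infty)$ with $P(0)=0$ and $C^{-1}\rho^\gamma-C\leq P(\rho)\leq C(1+\rho^\gamma)$. For all data of finite energy and all $T>0$, system \eqref{NS} with no-slip boundary conditions has a finite-energy weak solution.
\end{cor}

For $P(\rho)=\rho^\gamma(2+\sin\rho)$, condition \eqref{BJ} requires $\gamma>3$. For $P(\rho)=\rho^\gamma(2+\sin e^\rho)$, it fails for every $\gamma$. Corollary~\ref{cor:BJ} covers both laws for all $\gamma\geq9/5$. The reason is that the weights of \cite{BJ} require the growth rate of oscillations to be integrable against the density. Step~3 in the proof of Theorem~\ref{thm:compact} only needs it to be integrable in time along almost every path. In exchange, our argument gives no modulus of compactness, whereas that of \cite{BJ} is quantitative.

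\begin{remark}
Three cases are not covered.
\begin{itemize}
\item If $\max\{\beta,\gamma\}\leq3/2$, our estimates do not control the convective term.
\item If $\gamma>3/2$ but $3\beta+5\gamma<9$, we do not obtain (S4)(a), which is what keeps the labels bounded along paths. In this range, for constant viscosities and pressures which are eventually increasing, the results of \cite{FNP,F02} apply and are not contained in ours.
\item If the shear viscosity depends on the density, formula \eqref{Gn} is lost, and with it the closed equation for the labels.
\end{itemize}
\end{remark}

\end{document}
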